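# Embeddability in a fixed manifold is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge2$ we construct a closed $2k$-manifold for which no algorithm decides whether a given $k$-complex embeds in it. For $k=208$ the manifold can be taken simply connected. For $k\ge 3$ and a closed $(k-1)$-connected $2k$-manifold other than a homotopy sphere, we show that the embedding problem is equivalent to Hilbert's tenth problem over the rationals.

The same tools reduce Hilbert's tenth problem over the rationals to PL embeddability in Euclidean space, already for $6$-complexes in $\mathbb R^9$.

## 1 Introduction

A basic task of topological graph theory is to decide whether a graph embeds in a given surface. Its analogue in higher dimensions concerns $k$-complexes in a $2k$-manifold. For a fixed PL manifold $M$, let $\mathrm{Embed}(k,M)$ be the problem of deciding whether a finite simplicial complex of dimension at most $k$ embeds in $M$. Paták and Tancer [15, Question 9] asked:

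**Question 1.** For which $2k$-manifolds $M$ is $\mathrm{Embed}(k,M)$ decidable?

The closest earlier results are these:

- For $k=1$ and any closed surface, the problem is solvable in linear time [13].
- For $k\ge3$ and $M=\mathbb R^{2k}$, it is solvable in polynomial time, using the van Kampen obstruction [11].
- For $k\ge3$ and $M$ compact and $(k-1)$-connected, it reduces to a special system of quadratic Diophantine equations, and its mod $2$ relaxation is decidable [15].

Paták and Tancer suspected that their systems can be solved algorithmically when $M$ is sufficiently nice. To our knowledge, no $2k$-manifold was known for which PL embeddability of $k$-complexes is undecidable.

### 1.1 Results and techniques

Our first result says that the theorem for surfaces extends to no higher dimension.

**Theorem 1.1.** *For every $k\ge2$ there is a closed orientable $2k$-manifold $M$ such that $\mathrm{Embed}(k,M)$ is undecidable.*

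This theorem and the next two hold both for PL embeddings and for topological embeddings.

The method comes from the work of Malestein, Rivin and Theran [9, Section 5] on curves with a prescribed intersection pattern. They pass to $\mathbb Z/2$-homology and read off linear independence from the pattern. We do the same with $k$-cycles, using disjoint copies of the van Kampen–Flores complex to prescribe the pattern. For Theorem 1.1, a relation in a group determines whether $M$ has room for the resulting independent classes.

**Simply connected manifolds.** The manifolds of Theorem 1.1 have fundamental groups with unsolvable word problem. Undecidability also occurs without a fundamental group.

**Theorem 1.2.** *There is a closed simply connected $416$-manifold $M$ such that $\mathrm{Embed}(208,M)$ is undecidable.*

**Highly connected manifolds.** For the closed manifolds in the setting of [15], we determine the difficulty of the problem exactly. Write $\mathrm{H10}(\mathbb Q)$ for the problem of deciding whether an integer polynomial in several variables has a rational zero. All our reductions are computable many-one reductions.

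**Theorem 1.3.** *Let $k\ge3$, and let $M$ be a closed $(k-1)$-connected $2k$-manifold with $H_k(M;\mathbb Z)\ne0$. Then $\mathrm{Embed}(k,M)$ and $\mathrm{H10}(\mathbb Q)$ reduce to each other.*

This applies, for example, to $3$-complexes in $S^3\times S^3$. When $H_k(M;\mathbb Z)=0$, the problem is the same as for $\mathbb R^{2k}$. The theorem is an equivalence, and it neither uses nor proves the undecidability of $\mathrm{H10}(\mathbb Q)$.

**Euclidean space.** One of the two reductions carries over to $\mathbb R^d$ when the codimension is smaller.

**Theorem 1.4.** *Let $\ell\ge2$ be even and $d\ge4\ell+1$. Then $\mathrm{H10}(\mathbb Q)$ reduces to PL embeddability of $(d-\ell-1)$-complexes in $\mathbb R^d$.*

These problems were known to be NP-hard [11]. Filakovský, Wagner and Zhechev [5] announced that they are undecidable, but Skopenkov [18] found a gap in the proof. We follow the strategy of [5], and observe that over $\mathbb Q$ an odd linking number can replace a linking number of $\pm1$.

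## 2 Forcing odd intersections

In this section $k\ge 2$, $M$ is a closed connected $2k$-manifold, and homology and intersection numbers are taken mod $2$.

### 2.1 The van Kampen–Flores complex

Let $J$ be the $k$-skeleton of the simplex with vertices $0,1,\dots,2k+2$. For a $(k+1)$-subset $a$ of $\{1,\dots,2k+2\}$, let $\bar a$ be its complement, $\sigma_a$ the face it spans, and $O_a$ the $k$-sphere $\partial(0*\sigma_a)$. Fix one such subset $a_0$, and put
$$\sigma=\sigma_{a_0},\qquad \tau=\sigma_{\bar a_0},\qquad O=O_{a_0}.$$

Place $\sigma$ and $\tau$ in complementary subspaces of $\mathbb R^{2k}$, with barycenters at the origin. Their convex hull $C$ has boundary $\partial\sigma*\partial\tau$, which contains every other face of $J$ that misses the vertex $0$. Regard $S^{2k}$ as the union of $C$ and a cone on $\partial C$, and put $0$ at the apex. This gives the *model map* $J\to S^{2k}$. Its only singularity is one transverse crossing of $\sigma$ and $\tau$.

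For a closed connected $k$-manifold $N$, let $J[N]$ be obtained from $J$ by replacing $\sigma$ with $N$ minus an open ball. We keep the names of the faces and of the $O_a$. Thus $O\cong N$, the other $O_a$ are spheres, and $J[S^k]=J$.

**Lemma 2.1.** *Suppose that $N$ and a $k$-sphere $S$ are submanifolds of $M$ meeting transversely in one point. Let $B$ be a small ball about that point. Then $J[N]$ has a PL embedding in $B\cup N\cup S$ in which the modified face is $N\setminus\operatorname{int}B$.*

*Proof.* Identify $(\partial B,\,N\cap\partial B,\,S\cap\partial B)$ with $(\partial C,\partial\sigma,\partial\tau)$, and $B$ with the cone on $\partial C$. The model map embeds in $B$ all faces other than $\sigma$ and $\tau$. For these two use $N\setminus\operatorname{int}B$ and $S\setminus\operatorname{int}B$. ∎

### 2.2 The parity identity

For $N=S^k$, identities of the following kind appear in [15, 4], and for graphs in [7].

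**Lemma 2.2.** *For every topological embedding $f:J[N]\to M$,*
$$\sum_{\{a,\bar a\}}f_*[O_a]\cdot f_*[O_{\bar a}]=1.$$

*Proof.* For a general position map $f$, let $v(f)$ be the sum of $f\lambda\cdot f\mu$ over unordered pairs of disjoint $k$-faces. During a generic homotopy, the terms change only when a $(k-1)$-face passes through a disjoint $k$-face $\mu$. That $(k-1)$-face lies in exactly two $k$-faces disjoint from $\mu$, so $v$ is a homotopy invariant. A close approximation of an embedding has $v=0$. By comparison with the model map, every general position map of $J$ to a ball has $v=1$.

The star $T$ of the vertex $0$ is contractible and contains the $(k-1)$-skeleton of $J$. Homotope $f$ to a general position map that sends $T$ into a ball $B$. Extend $f|_T$ generically to $g:J\to B$. For each $k$-face $\lambda$, the chain $z_\lambda=f\lambda+g\lambda$ is a cycle. It vanishes for $\lambda\subset T$, and it represents $f_*[O_a]$ for $\lambda=\sigma_a$. So the sum in the statement equals
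$$\sum_{\{\lambda,\mu\}}z_\lambda\cdot z_\mu=v(f)+v(g)+\sum_{(\lambda,\mu)}f\lambda\cdot g\mu ,$$
where the sums run over unordered and ordered disjoint pairs, respectively.

For fixed $\lambda$, the faces disjoint from $\lambda$ form a sphere. Its image under $g$ is null-homologous, so it has zero intersection with $z_\lambda$. We may therefore replace $f\lambda$ by $g\lambda$ in the last sum, which becomes $2v(g)=0$. What remains is $v(f)+v(g)=1$. ∎

### 2.3 Many copies

**Proposition 2.3.** *Suppose that $r$ copies of $J[N]$ are disjointly embedded in $M$. Let $V\subset H_k(M)$ be a subspace containing the classes of all their cycles $O_a$. Then the intersection form has rank at least $r$ on $V$. If the form is alternating, the rank is at least $2r$.*

*Proof.* By Lemma 2.2, the $i$-th copy carries classes $x_i,y_i\in V$ with $x_i\cdot y_i=1$. Classes from different copies are orthogonal, so $(x_i\cdot y_j)$ is the identity matrix. In the alternating case, the Gram matrix of all $2r$ classes is the standard symplectic matrix. ∎

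## 3 Undecidability in every dimension

We keep mod $2$ coefficients. Fix disjoint recursively enumerable sets $\mathcal A,\mathcal B\subset\mathbb N$ that are *recursively inseparable*: no decidable set contains $\mathcal A$ and misses $\mathcal B$. We construct one manifold $M$ and a computable sequence of complexes $K_n$ that embed in $M$ for $n\in\mathcal A$, but not for $n\in\mathcal B$.

### 3.1 The group

This use of inseparable sets in group theory goes back to Miller [12].

**Lemma 3.1.** *There are a finitely presented group $G$, an element $\gamma\in G$ of infinite order, and a computable sequence of words $w_n$, such that $w_n=1$ for $n\in\mathcal A$ and $w_n=\gamma$ for $n\in\mathcal B$.*

*Proof.* Let $G_0$ have generators $\gamma,w_0,w_1,\dots$ and the stated relations. It is free, with $\gamma$ in a basis. Amalgamate $G_0*F(x,y)$ with the free group $F(x',y')$ by setting
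$$w_n\,x^nyx^{-n}=(x')^ny'(x')^{-n}\qquad(n\ge0).$$
The elements on each side freely generate a free subgroup, so $G_0$ embeds in the amalgam. The amalgam is generated by $\gamma,x,y,x',y'$, has recursively enumerable relations, and contains each $w_n$ as an explicit word. By Higman's theorem [8], every finitely generated recursively presented group embeds in a finitely presented one. ∎

Let $X$ be the $2$-complex of a finite presentation of $G$.

### 3.2 The manifold

Take an orientable $2k$-dimensional handlebody with one $0$-handle and a $1$-handle for each generator. Its boundary has dimension at least $3$. So any finite list of words can be represented by disjoint simple curves in the boundary that run straight along the $1$-handles. Further words can be added later, avoiding thin tubes about the earlier curves.

Join these curves to the core wedge of circles, radially in the $1$-handles and by coning in the $0$-handle. This embeds the mapping cylinders of the words so that they meet only in the core.

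Attach $2$-handles along curves representing the relators. We obtain a manifold $U\supset X$ with $\pi_1(U)=G$. Let $U'$ be a second copy of $U$, and put
$$M_0=U\cup_\partial\bigl(U'\,\#\,(S^k\times S^k)\bigr),\qquad b=\dim H_k(M_0),\qquad r=b+1 .$$
The connected sum is taken outside a collar of $\partial U'$.

Choose $r$ further curves in $\partial U$ as above, each representing $\gamma$. Push them into the collar of $\partial U'$, and take thin disjoint tubes $S^1\times D^{2k-1}$ about the resulting circles. Choose the product structures so that the annuli traced by the pushing meet the tubes in $S^1\times(\text{radius})$.

Let $Y$ be $S^{k-1}\times S^k$ minus an open ball disjoint from $S^{k-1}\vee S^k$. Define $M$ by replacing each tube with $S^1\times Y$. The $i$-th new piece contains submanifolds
$$N_i=S^1\times S^{k-1},\qquad S_i=\mathrm{pt}\times S^k,$$
which meet transversely in one point. Let $W\subset H_k(M)$ be the span of the $[S_i]$.

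**Lemma 3.2.** *The intersection form has rank at most $b$ on $W^\perp$. Moreover, $W^\perp$ contains the image of $H_k(\widetilde M)$, where $\widetilde M$ is the universal cover.*

*Proof.* Collapsing $Y$ to a disc gives a map $M\to M_0$. By excision, it induces an isomorphism from homology relative to the new pieces to homology relative to the tubes. So the kernel of $H_k(M)\to H_k(M_0)$ comes from the new pieces. Each of these has two-dimensional $H_k$, and therefore $\dim H_k(M)\le b+2r$.

The subspace $W$ is isotropic, and pairing with the $N_i$ shows that $\dim W=r$. By Poincaré duality, $\dim W^\perp/W\le b$. This proves the first claim.

The composite $M\to M_0\to U$, where the second map collapses the summand and folds the double, sends each circle factor $S^1$ to $\gamma$. Hence these circles have infinite order in $\pi_1(M)$. Slide a lift $\widetilde S$ of $S_i$ around the circle factor $j$ times. This shows that $\widetilde S$ is homologous to $h^j\widetilde S$, where $h$ is a deck transformation of infinite order. For large $j$, this translate misses any given compact set. Thus a cycle in $\widetilde M$ has zero intersection with every lift of $S_i$, and its projection is orthogonal to $[S_i]$. ∎

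### 3.3 Proof of Theorem 1.1

Take $r$ disjoint copies of $J[S^1\times S^{k-1}]$. In the modified face of the $i$-th copy, fix a circle $c_i=S^1\times\mathrm{pt}$. Form $K_n$ from these copies and $X$ by attaching

- a disc along the word $w_n$, and
- for each $i$, an annulus with one end on $c_i$ and the other along the word $\gamma$.

This is a $k$-dimensional polyhedron, and a triangulation of it is computable from $n$.

**If $n\in\mathcal B$, there is no topological embedding.** Here $\gamma=w_n$ in $G$, so every $c_i$ is null-homotopic in $K_n$. Suppose that $K_n$ embeds in $M$.

We claim that the class of every $O_a$, in every copy, comes from $\widetilde M$. For the spheres this is clear. If $k\ge3$, then $c_i$ generates $\pi_1(O)$, so $O$ lifts too. If $k=2$, compressing the torus $O$ along a null-homotopy of $c_i$ shows that its class is represented by a sphere.

By Lemma 3.2, all these classes lie in a subspace on which the form has rank at most $b<r$. This contradicts Proposition 2.3.

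**If $n\in\mathcal A$, there is a PL embedding.** Embed the $i$-th copy near $N_i\cup S_i$ by Lemma 2.1, and use the given $X\subset U$. The $i$-th annulus runs through the mapping cylinder of the $i$-th curve representing $\gamma$, then through the collar, and finally along $S^1\times(\text{arc})$ in $S^1\times Y$. The arc is chosen to meet $S^{k-1}\vee S^k$ only at its endpoint.

Add a curve in $\partial U$ representing $w_n$, together with its mapping cylinder in $U$, and extend it straight through the collar of $\partial U'$. Beyond the collar, nothing has yet been embedded. Since $w_n=1$ in $\pi_1(U')$, the curve bounds a generically immersed disc there, missing the summand $S^k\times S^k$. For $k\ge3$ this disc is embedded, and we are done.

For $k=2$ we use Norman's trick [14]. Tube the disc to $S^2\times\mathrm{pt}$. It now meets each parallel copy of $\mathrm{pt}\times S^2$ once. For each double point, choose a separate copy and an arc in the disc from the double point to that copy, with all arcs disjoint. Tube the other sheet at the double point along the arc into the copy. This removes all double points, and it changes the domain only by connected sums with spheres. So we obtain an embedded disc.

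An algorithm for $\mathrm{Embed}(k,M)$ would therefore separate $\mathcal A$ from $\mathcal B$. ∎

## 4 A simply connected example

From now on, coefficients are integral unless stated otherwise.

### 4.1 Quadratic systems

A *quadratic system* $q$ is a finite list of integer quadratic forms $\sum_{i\le j}c_{ij}x_ix_j$ in variables $x_0,\dots,x_n$. A *solution* is a common zero with $x_0=1$. A rational common zero with $x_0\ne0$ can be scaled to a rational solution.

**Lemma 4.1.**

1. *It is undecidable whether a quadratic system has an integer solution.*
2. *From an integer polynomial $p$ one can compute a quadratic system that has an integer solution if $p$ has a rational zero, and has no rational solution otherwise.*

*Proof.* Any polynomial equation becomes a quadratic system if we introduce variables for products and homogenize with $x_0$. This preserves solvability over both $\mathbb Z$ and $\mathbb Q$. So (1) is the unsolvability of Hilbert's tenth problem [10].

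For (2), apply the same procedure to
$$D^{\deg p}\,p(y_1/D,\dots,y_m/D)=0,\qquad\text{where } D=1+t_1^2+t_2^2+t_3^2+t_4^2 .$$
Over $\mathbb Z$ the expression $D$ takes every positive value, and over $\mathbb Q$ it never vanishes. ∎

The next construction is due to Čadek, Krčál, Matoušek, Vokřínek and Wagner [2]. For even $\ell$, start with a wedge of $\ell$-spheres $\Sigma_0,\dots,\Sigma_n$. For each form of $q$, attach a $2\ell$-cell along the sum of Whitehead products $\sum c_{ij}[\Sigma_i,\Sigma_j]$. Using simplicial representatives of the attaching maps, one computes a simplicial complex $Z_\ell(q)$ of this form.

**Lemma 4.2.** *There is a map $Z_\ell(q)\to S^\ell$ with degree $x_i$ on each $\Sigma_i$ if and only if $(x_0,\dots,x_n)$ is a common zero of $q$. In particular, an integer solution gives a retraction onto $\Sigma_0$.*

*Proof.* The attaching maps are sent to $\bigl(\sum c_{ij}x_ix_j\bigr)[\iota,\iota]$. For even $\ell$, the Whitehead square $[\iota,\iota]\in\pi_{2\ell-1}(S^\ell)$ has infinite order. ∎

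### 4.2 An inflexible manifold

Arkowitz and Lupton [1, Example 5.1] constructed the following rational homotopy type, and Crowley and Löh [3] showed that a manifold realizes it.

**Proposition 4.3** ([1, 3]). *There is a closed simply connected smooth $208$-manifold $N_0$ whose rational homotopy groups lie in degrees $8,10,33,35,37,119$, and such that every self-map of its rationalization has degree $0$ or $\pm1$.*

Put $N=N_0\,\#\,(S^2\times S^{206})$, and let $\alpha\subset N$ be the sphere $S^2\times\mathrm{pt}$. Let $\varphi:N\to S^2$ be the collapse to $S^2\times S^{206}$ followed by projection.

**Lemma 4.4.** *If $h:N\to N$ has odd degree, then $\varphi\circ h$ has degree $\pm1$ on $\alpha$.*

*Proof.* Collapsing $S^2\vee S^{206}$ gives a degree one map $c:N\to N_0$. The composite of $c\circ h$ with rationalization is null-homotopic on $S^2\vee S^{206}$, because the relevant homotopy groups vanish. So it factors through $c$ up to homotopy. This gives a self-map of the rationalization of $N_0$ of degree $\deg h$. Hence $\deg h=\pm1$.

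By Poincaré duality, $h^*$ is then split injective on $H^2(N)\cong\mathbb Z$, so it is $\pm1$ there. ∎

### 4.3 Proof of Theorem 1.2

Let $k=208$ and $M=N\times S^k$. Given $q$, form $K$ by gluing $Z_2(q)$ to $J[N]$, identifying $\Sigma_0$ with the copy of $\alpha$ in the modified face. By Lemma 4.1(1), it suffices to show that $K$ embeds in $M$ exactly when $q$ has an integer solution.

Suppose that $q$ has one. Embed $J[N]$ by applying Lemma 2.1 to $N\times\mathrm{pt}$ and $\mathrm{pt}\times S^k$. Extend the map over $K$ by the retraction of Lemma 4.2. The added part has dimension $4$, and $4+k<2k$. General position relative to $J[N]$ now gives a PL embedding.

Conversely, let $f:K\to M$ be a topological embedding, and let $p:M\to N$ be the projection. The group $H_k(M)$ has basis $[N],[S^k]$. Every map $S^k\to N$ has degree zero, since $H^2(N;\mathbb Q)\neq0$. So each $O_a$ other than $O$ represents a multiple of $[S^k]$, and any two such classes are orthogonal.

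Lemma 2.2 therefore forces $p\circ f|_O:N\to N$ to have odd degree. By Lemma 4.4, the map $\varphi\circ p\circ f$ has degree $\pm1$ on $\Sigma_0$. Lemma 4.2 gives an integer common zero with $x_0=\pm1$, and after a change of sign this is a solution. ∎

**Question 2.** What is the least $k$ for which some closed simply connected $2k$-manifold has an undecidable PL embedding problem for $k$-complexes?

## 5 Highly connected manifolds

Let $M$ be as in Theorem 1.3. Then $H=H_k(M)$ is free and nonzero, and its intersection form is unimodular.

### 5.1 The embedding criterion

For an oriented $k$-simplex $\lambda$ of a $k$-complex $K$, let $\lambda^*\in H^k(K)$ be the class of its indicator cochain. Let $A(K)$ be the abelian group generated by symbols $[\xi,\eta]$, bilinear in $\xi,\eta\in H^k(K)$, subject to
$$[\xi,\eta]=(-1)^k[\eta,\xi],\qquad [\lambda^*,\mu^*]=0\ \text{ whenever }\lambda\cap\mu\ne\emptyset .$$
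This is a presentation of the top equivariant cohomology group of the deleted product used in [15]. The coboundary relations there are the relations in $H^k(K)$ here.

For a general position map $g:K\to\mathbb R^{2k}$ and a homomorphism $\psi:C_k(K)\to H$, put
$$o(K)=\sum(g\lambda\cdot g\mu)\,[\lambda^*,\mu^*],\qquad \omega(\psi)=\sum(\psi\lambda\cdot\psi\mu)\,[\lambda^*,\mu^*].$$
Both sums run over unordered pairs of disjoint $k$-simplices. The van Kampen class $o(K)$ does not depend on $g$, and $2o(K)=0$.

**Proposition 5.1** ([15, Theorems 4 and 6]). *If $K$ embeds topologically in $M$, then $\omega(\psi)=o(K)$ for some $\psi$. Conversely, if such a $\psi$ exists, then $K$ has a PL embedding in $M$.*

### 5.2 From complexes to equations

The condition $\omega(\psi)=o(K)$ is a computable system of integer equations
$$Q(\psi)-\theta=L(\zeta).$$
Here $Q$ is homogeneous quadratic, $\theta$ lists the numbers $g\lambda\cdot g\mu$, and $L$ is the linear map describing the relations of $A(K)$.

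Suppose there is a rational solution with odd common denominator $m$. Then $m\psi$ and $m^2\zeta$ are integral, and
$$\omega(m\psi)=m^2o(K)=o(K).$$
So $K$ embeds if and only if the system has a rational solution with odd denominators.

By the three-square theorem, a rational number $x$ has odd denominator if and only if $7x^2+2$ is a sum of three rational squares (see [16]). Impose this condition on every unknown, and combine all the equations into one by summing their squares. This reduces $\mathrm{Embed}(k,M)$ to $\mathrm{H10}(\mathbb Q)$.

The rest of the section gives the opposite reduction.

### 5.3 Frames

The form on $H/2H$ has a symplectic basis if it is alternating, and an orthonormal basis otherwise. Put $r=\frac12\operatorname{rank}H$ in the first case and $r=\operatorname{rank}H$ in the second. Lift the basis, orthogonalize its blocks over the rationals with odd denominators, and clear denominators. We obtain $y_i,z_i\in H$, for $1\le i\le r$, such that $y_i\cdot z_i$ is odd and vectors with different indices are orthogonal. In the second case $y_i=z_i$.

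A *frame* is a disjoint union of $r$ copies of $J$. Its oriented spheres $O_a$ form a basis of its $k$-th homology. The *standard assignment* sends $O_{a_0}$ and $O_{\bar a_0}$ in the $i$-th copy to $y_i$ and $z_i$, and sends the other $O_a$ to zero.

**Lemma 5.2.** *Under any topological embedding of a frame in $M$, its cycles span $H\otimes\mathbb Q$.*

*Proof.* By Proposition 2.3, they span $H/2H$. ∎

### 5.4 Imposing bilinear equations

Let each of $P$ and $P'$ be the disjoint union of a frame and some $k$-spheres. Their *basic cycles* are the $O_a$ and the additional spheres. We write $u$ for basic cycles of $P$ and $v$ for those of $P'$. Given an assignment of classes in $H$ to the basic cycles, let $\langle u,v\rangle$ be the intersection number of the classes assigned to $u$ and $v$.

**Proposition 5.3.** *From integer equations*
$$\sum_{u,v}c^{\,t}_{uv}\langle u,v\rangle=0\qquad(t=1,\dots,m)\tag{1}$$
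*one can compute a $k$-complex $K$ with the following properties.*

1. *If $K$ embeds topologically in $M$, then (1) holds for an assignment in which the frame of $P$ and the frame of $P'$ each span $H\otimes\mathbb Q$.*
2. *If (1) holds for an assignment that is standard on both frames, then $K$ has a PL embedding in $M$.*

*Proof.* Let
$$K_0=P\sqcup P'\sqcup F\sqcup D_1\sqcup\dots\sqcup D_m\sqcup E,$$
finely subdivided, where $F$ is a third frame and the $D_t$ and $E$ are $k$-spheres. The basic cycles $z$ of $K_0$ form a basis of $H_k(K_0)$. The dual class $z^*$ is represented by any suitably oriented simplex in $\sigma_a$ if $z=O_a$, and by any suitably oriented simplex of $z$ if $z$ is a sphere component.

**The construction.** To *join* two classes $\xi$ and $\eta$, write each as a sum of terms $\pm z^*$, allowing repetitions. For every term, choose a new oriented simplex representing it, in the interior of the corresponding face or sphere, and subdivide it at its center. Identify the discs chosen for $\xi$ to a single oriented disc. Do the same for $\eta$. Finally, identify the centers of the two resulting discs.

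We join the following pairs:

- **(a)** $\bigl(u^*+\sum_tc^{\,t}_{uv}D_t^*,\ v^*+E^*\bigr)$, $(u^*,E^*)$ and $(D_t^*,v^*)$, for all $u,v,t$;
- **(b)** the duals of two distinct basic cycles of $P$ that are not both in its frame, and likewise for $P'$;
- **(c)** the dual of a basic cycle of $F$ and the dual of a basic cycle of $P\sqcup P'$.

All chosen discs are taken far apart, so the quotients are simplicial complexes. Let $K_1$ be the result of the disc identifications, and $K$ the result of also identifying the centers.

Up to homotopy we have only attached arcs, so we may identify the groups $H_k$, and the groups $H^k$, of $K_0$, $K_1$ and $K$. The simplices of the disc built for $\xi$ represent $\xi$. Hence $[\xi,\eta]=0$ in $A(K)$ for every joined pair. Each of the three frames maps injectively to $K$, and the images of $E$ and $F$ are disjoint.

**Proof of property 1.** Let $f:K\to M$ be an embedding, and assign $f_*z$ to each basic cycle $z$. By Lemma 5.2, all three frames span. Since $f_*E$ is orthogonal to the classes of $F$, it is zero.

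Evaluation on the tensor
$$T_t=\sum_{u,v}c^{\,t}_{uv}\,u\otimes v-D_t\otimes E$$
defines a bilinear form on $H^k(K)$. We claim that $T_t(\lambda^*,\mu^*)=0$ whenever the $k$-simplices $\lambda,\mu$ of $K$ share a vertex.

A nonzero value requires $\lambda^*$ to involve $P$ or $D_t$, and $\mu^*$ to involve $P'$ or $E$. Two such simplices can meet only at the center of a join of type (a), with $(\lambda^*,\mu^*)$ equal to the joined pair up to signs. On the first pair in (a), the value of $T_t$ is $c^{\,t}_{uv}-c^{\,t}_{uv}=0$. On the other two pairs, every term vanishes. This proves the claim.

Let $f_1,f_2$ be close PL approximations of $f$, in general position with respect to each other. Then
$$\sum_{u,v}c^{\,t}_{uv}\langle u,v\rangle-f_*D_t\cdot f_*E=\sum_{\lambda,\mu}T_t(\lambda^*,\mu^*)\,(f_1\lambda\cdot f_2\mu).$$
On the right, the first factor vanishes when $\lambda$ and $\mu$ meet, and the second vanishes when they are disjoint. Since $f_*E=0$, we obtain (1).

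**The van Kampen class of $K$.** Consider either of the quotient maps $K_0\to K_1$ and $K_1\to K$. If two $k$-simplices $\lambda,\mu$ of the source have images that meet, then $[\lambda^*,\mu^*]=0$ in the group $A$ of the target.

For the second map this is immediate. For the first, it is also immediate unless the common vertex lies in an identified disc. In that case $\lambda^*$ and $\mu^*$ are, up to sign, terms of the class for which the disc was built. They are then also represented by unidentified simplices that meet at a vertex on the boundary of that disc, so the symbol vanishes.

It follows that the identity on symbols defines homomorphisms $A(K_0)\to A(K_1)\to A(K)$. These preserve the van Kampen class. To see this, compose the quotient map with a generic linear map of its target to $\mathbb R^{2k}$, and perturb the vertices. Pairs of simplices whose images in the target meet contribute zero. The other pairs keep their intersection numbers, and summing over preimages gives the van Kampen class of the target.

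On $K_0$ we may use model maps and embedded spheres, placed in disjoint balls. Therefore
$$o(K)=\sum_{\text{copies of }J}[\sigma^*,\tau^*],\tag{2}$$
where $\sigma^*$ and $\tau^*$ are the duals of $O_{a_0}$ and $O_{\bar a_0}$. Each summand is the image of the van Kampen class of a subdivided copy of $J$, so it has order at most $2$.

**Proof of property 2.** Extend the given assignment by the standard one on $F$, and by zero on the $D_t$ and $E$. Write $\psi_z$ for the class assigned to $z$. Define $\psi$ to be $\psi_z$ on one unidentified simplex representing $z^*$, for each $z$, and zero on all other simplices. Then
$$\omega(\psi)=\sum_{\{z,z'\}}(\psi_z\cdot\psi_{z'})\,[z^*,z'^*],$$
summed over pairs of distinct basic cycles.

The pairs lying in a common frame contribute exactly (2), by the choice of the $y_i$ and $z_i$. The pairs in (b) and (c) contribute zero, as do those involving a $D_t$ or $E$. For the remaining pairs, the joins in (a) give
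$$[u^*,v^*]=-\sum_tc^{\,t}_{uv}[D_t^*,E^*].$$
Their total contribution is
$$-\sum_t\Bigl(\sum_{u,v}c^{\,t}_{uv}\langle u,v\rangle\Bigr)[D_t^*,E^*]=0 .$$
So $\omega(\psi)=o(K)$, and Proposition 5.1 applies. ∎

### 5.5 Proof of Theorem 1.3

One reduction was given in Section 5.2. For the other, start with a polynomial, and let $q$ be the quadratic system in $x_0,\dots,x_n$ from Lemma 4.1(2).

Let $h_1,\dots,h_s$ be the classes of the standard assignment, numbered so that $\kappa=h_1\cdot h_2\ne0$. Let $P$ consist of a frame with basic cycles $u_1,\dots,u_s$ and spheres $U_1,\dots,U_n$. Let $P'$ consist of a frame with basic cycles $v_1,\dots,v_s$ and spheres $V_1,\dots,V_n$. Put $U_0=u_1$ and $V_0=v_2$.

Apply Proposition 5.3 to the following equations, for $1\le a,b\le s$ and $0\le i\le n$:
$$\kappa\,\langle u_a,v_b\rangle=(h_a\cdot h_b)\,\langle U_0,V_0\rangle,\tag{3}$$
$$\kappa\,\langle U_i,v_b\rangle=(h_1\cdot h_b)\,\langle U_i,V_0\rangle,\tag{4}$$
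$$\langle U_0,V_i\rangle=\langle U_i,V_0\rangle,\tag{5}$$
$$\sum_{i\le j}c_{ij}\langle U_i,V_j\rangle=0\quad\text{for each form of }q.\tag{6}$$
Call the resulting complex $K$.

Suppose that $q$ has an integer solution $x$. Use the standard assignment on both frames, and assign $x_ih_1$ to $U_i$ and $x_ih_2$ to $V_i$. Equations (3)–(6) hold, so $K$ has a PL embedding.

Suppose that $K$ embeds topologically. Then (3)–(6) hold for an assignment in which both frames span. Some $\langle u_a,v_b\rangle$ is therefore nonzero, and (3) gives $\delta:=\langle U_0,V_0\rangle\ne0$. Put $x_i=\langle U_i,V_0\rangle/\delta$, so that $x_0=1$.

By (4), $\langle U_i,v_b\rangle=x_i\langle U_0,v_b\rangle$ for all $b$. Since the classes of the $v_b$ span, the class of $U_i$ is $x_i$ times that of $U_0$. Now (5) gives $\langle U_i,V_j\rangle=\delta x_ix_j$, and (6) says that $x$ is a rational solution of $q$.

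By Lemma 4.1(2), $K$ embeds exactly when the original polynomial has a rational zero. ∎

## 6 Euclidean space

### 6.1 An odd linking number

Complexes that force an odd linking number go back to Segal and Spież [17] and to Freedman, Krushkal and Teichner [6]. We use the following version.

Take the complex $J$ of dimension $\ell+1$, and let $L$ be $J$ minus the interior of $\tau$. Write $L_j$ and $O_j$ for the $j$-fold suspensions of $L$ and $O$. The $\ell$-sphere $\partial\tau\subset L\subset L_j$ is disjoint from the sphere $O_j$.

**Lemma 6.1.** *In every PL embedding of $L_j$ in $S^{2\ell+2+j}$, the linking number of $\partial\tau$ and $O_j$ is odd.*

*Proof.* For $j=0$, extend the embedding generically over $\tau$. The extension has $v=1$, as in the proof of Lemma 2.2. The only disjoint pairs that can cross consist of $\tau$ and a face of $O$. So $\tau$ meets $O$ an odd number of times.

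For $j>0$, pass to the link of a suspension point. This gives a PL embedding of $L_{j-1}$ in $S^{2\ell+1+j}$, in which the copies of $\partial\tau$ and $O_{j-1}$ have odd linking number. Bound this copy of $\partial\tau$ by a chain in the link sphere. Near that sphere, $O_j$ is the product of $O_{j-1}$ with an interval, so the chain meets $O_j$ an odd number of times. Finally, the copy of $\partial\tau$ is homologous to the original one along the cone, in the complement of $O_j$. ∎

### 6.2 Proof of Theorem 1.4

Put $j=d-2\ell-2$. Given a polynomial, take $q$ from Lemma 4.1(2). Form $K$ from $L_j$ and $Z_\ell(q)$ by attaching a cylinder $S^\ell\times[0,1]$ with ends $\partial\tau$ and $\Sigma_0$. Then $\dim K=d-\ell-1$, and embeddability in $\mathbb R^d$ is the same as in $S^d$.

Suppose that $q$ has an integer solution. Remove from $\tau$ a small ball about the double point of the model map. This embeds $L$ and the cylinder in $S^{2\ell+2}$. Suspending the sphere and $L$ embeds $L_j$ and the cylinder in $S^d$. Extend over $Z_\ell(q)$ by the retraction to $\Sigma_0$. A small neighborhood of $\Sigma_0$ misses $L_j$, and the part of $K$ mapped into it has dimension at most $2\ell$. Since $4\ell<d$, general position gives a PL embedding.

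Conversely, suppose that $K$ is PL embedded in $S^d$. The sphere $O_j$ has codimension $\ell+1\ge3$. Its complement is simply connected by general position, and has the homology of $S^\ell$ by Alexander duality. Hence the complement is homotopy equivalent to $S^\ell$.

We obtain a map $Z_\ell(q)\to S^\ell$ whose degree on $\Sigma_0$ is, up to sign, the linking number in Lemma 6.1. By Lemma 4.2, $q$ has a common zero with $x_0$ odd, and so it has a rational solution. Lemma 4.1(2) completes the proof. ∎
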